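\documentclass[oneside]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Equidistribution of values of quadratic and linear forms on homogeneous varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sharp exponent of quantitative non-divergence for the spherical
averages of any semisimple group defined over the real algebraic numbers, acting
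in any representation. We also show that the exponent strictly improves once the
vectors on an explicit cone are discarded. This gives ergodic theorems for Siegel
transforms on homogeneous varieties, up to and including the critical case. As an
application we prove the quantitative Oppenheim conjecture for Gram matrices of
primitive $m$-tuples in $\Z^d$, for irrational forms with algebraic coefficients,
in every indefinite signature and for every $m<d$.
\end{abstract}
\maketitle

\section{Introduction.}

Suppose that a polynomial map takes a dense set of values at the integer points
of a variety. One then expects the number of integer points of norm at most $T$
with values in a given region to be asymptotic to the corresponding volume. When
the map is invariant under a semisimple group $H$, this number can be studied by
averaging a Siegel transform over large spheres in $H$. Ratner's theorems
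determine the limits of such averages for bounded functions. Siegel transforms
are usually unbounded, so the central problem is to control the cusp.

For an irrational indefinite quadratic form of signature $(p,q)$, with $p\ge q$,
density is due to G. Margulis \cite{Ma} and the asymptotic lower bound to S.G.
Dani and Margulis \cite{DM2}. A. Eskin, Margulis and S. Mozes \cite{EMM1} proved
the asymptotic formula for $p\ge3$. O. Sargent \cite{Sa} carried their method
over to linear maps on rational quadratic surfaces, with the same restriction on
the signature of the kernel. The signatures $(2,2)$ and $(2,1)$ are critical for
the method, and both papers give counterexamples there. Under Diophantine
conditions the formula was recovered for signature $(2,2)$ in \cite{EMM2}, and
for signature $(2,1)$ by W. Kim \cite{Ki}. Recently Kim and H. Oh \cite{KO}
treated the determinant on lattices of matrices, which is also critical. Each of
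these proofs depends on the particular representation involved.

Density is known for much more than the values of a form. Let $Q$ be an
irrational indefinite form on $\R^d$, $d\ge3$. For $x=(x_1,\dots,x_m)\in(\R^d)^m$
write $Q[x]$ for the Gram matrix $(Q(x_i,x_j))$, and call $x$ \emph{primitive} if
it is part of a basis of $\Z^d$. For $m<d$, the Gram matrices of primitive tuples
are dense among those of real tuples. This was shown by Dani and Margulis
\cite{DM1} for $m=2$ and by A. Borel and G. Prasad \cite{BP} in general. The
counting problem has been solved at the two ends of the range: for $m=1$ as above,
and for $m=d$, where the Siegel transform is bounded, by A. Gorodnik and B. Weiss
\cite{GW}. Our first Theorem covers every $m<d$.

Call a field $\F\subset\R$ \emph{Diophantine} if for all $\xi_1,\dots,\xi_l\in\F$
there is $A>0$ such that every nonzero sum $\sum n_i\xi_i$, with $n\in\Z^l$, has
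absolute value at least $A^{-1}|n|^{-A}$. Examples are the real algebraic numbers
and the field generated by almost any finite tuple of real numbers.

\begin{thm}\label{frames}
Let $Q$ be a non-degenerate quadratic form on $\R^d$, $d\ge3$, of signature
$(p,q)$ with $p\ge q\ge1$, and let $1\le m<d$. Let $R$ be a compact set of
symmetric $m\times m$ matrices. Suppose that:
\begin{enumerate}
\item $Q$ has coefficients in a Diophantine field and is not proportional to a
rational form.
\item The boundary of $R$ is null, and its interior contains $Q[x]$ for some real $x$.
\item\label{exc} No primitive $x$ with $Q[x]\in R$ lies in a rational subspace
$W\neq\R^d$ of dimension $m$ or $m+1$ which contains its $Q$-orthogonal
complement $W^\perp$.
\end{enumerate}
Then, for any norm on $(\R^d)^m$, as $T\to\infty$,
\[
\left|\{x\text{ primitive}:Q[x]\in R,\ \|x\|\le T\}\right|\sim
\frac{\Vol\{x\in(\R^d)^m:Q[x]\in R,\ \|x\|\le T\}}{\zeta(d)\zeta(d-1)\cdots\zeta(d-m+1)}.
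\]
With $r=\min(m,q)$, the volume has order $T^{r(d-r-1)}$ if $2r<d$, and order
$T^{r(d-r-1)}\log T$ if $2r=d$.
\end{thm}

\begin{rem}
A subspace $W$ as in condition \eqref{exc} has dimension at least $p$, the form
$Q|_W$ has rank $2\dim W-d$, and every hyperplane containing $W$ is tangent to
the cone $Q=0$. So the condition is automatic in each of the following cases:
$m\le p-2$; $m\ne d-2$ and $R$ consists of non-singular matrices; the form dual
to $Q$ has no nontrivial rational zero. It cannot be omitted in general, see
Section \ref{counter}.
\end{rem}

The cusp estimate behind Theorem \ref{frames} holds for all semisimple groups.
Let $V=\R^d$, and let $H\subset SL(V)$ be connected and semisimple without compact
factors. Let $K$ be a maximal compact subgroup, with Haar probability measure
$\nu$. Let $\fa^+$ be a closed Weyl chamber and $2\rho$ the sum of the positive
restricted roots, counted with multiplicity. For a representation $U$ of $H$ and
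$Y\in\fa^+$, let $-\omega_U(Y)$ be the least eigenvalue of $Y$ on $U$, and let
$U_Y$ be its eigenspace. Put
\[
\theta(U)=\min_{Y\in\fa^+\setminus\{0\}}\frac{2\rho(Y)}{\omega_U(Y)}\in(0,\infty].
\]
Call $Y$ \emph{critical} if it attains the minimum. The \emph{critical cone}
$\cC(U)$ is the Zariski closure of the union of the sets $HU_Y$ over critical $Y$.

\begin{thm}\label{main}
Suppose that the Lie algebra of $H$ is defined over a Diophantine field, and put
$\theta=\theta(V)$. The following hold uniformly in $h\in H$ and $0<\eps<1$.
\begin{enumerate}
\item[(I)] For every $\iota>0$,
\[
\nu\{k\in K:|hkv|\le\eps\text{ for some }v\in\Z^d\setminus\{0\}\}\ll_\iota\eps^{\theta-\iota}.
\]
\item[(II)] There is $\eta>0$ such that
\[
\nu\{k\in K:|hkv|\le\eps\text{ for some }v\in\Z^d\setminus\cC(V)\}\ll\eps^{\theta+\eta}.
\]
\end{enumerate}
\end{thm}

\begin{rem}
The exponent in (I) is best possible in general (Proposition \ref{sharp}). Nothing
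is assumed about irreducibility, fixed vectors, intermediate subgroups, or the
direction in which $h$ tends to infinity. Applied to exterior powers, (II) gives
moment bounds of the kind proved in \cite{EMM2,Ki,KO}, for every critical
representation (Theorem \ref{ergodic}). It also extends the counting theorem of
\cite{Sa}, for Diophantine data, to varieties of tuples and to the critical
signatures (Theorem \ref{linear}).
\end{rem}

\begin{rem}
In the cases they treat, \cite{EMM2,Ki,KO} use weaker Diophantine conditions than
ours, and they also count the points in exceptional subspaces. We do not count
these points, and we obtain no error terms.
\end{rem}

\subsection*{Outline of the paper}
Section \ref{setup} states the results for general homogeneous varieties. Theorem
\ref{main} is proved in Section \ref{upper}, without constructing a Margulis
function. We first obtain the sharp estimate for a single vector, by comparing a
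regularisation of $\log|hv|$ with a Busemann function. We then follow a short
sublattice back to the last time at which it was not separated from the rest of
the lattice. This gives inequalities between the tail exponents of the successive
minima, which a maximum principle resolves. The comparison of neighbouring
dimensions goes back to \cite{EMM1}. Keeping track of the distance to the fixed
vectors is an idea of Y. Benoist and J.-F. Quint \cite{BQ}, also used in
\cite{Sa}. Keeping track of the distance to an exceptional locus, and showing
that this distance is rarely small, is the strategy of \cite{Ki,KO}. Section
\ref{erg} contains the ergodic theorems, Section \ref{count} the counting
argument, and Section \ref{counter} the counterexamples.

\section{Set up.}\label{setup}

\subsection{Main results.}
Throughout, $H$ is as in Theorem \ref{main}. In this section and in Sections
\ref{erg} and \ref{count} we also fix the following data. The group $G\supset H$
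is the identity component of the real points of a semisimple $\Q$-subgroup of
$SL_d$, and $\Gamma=G\cap SL_d(\Z)$. We assume that $H\Gamma$ is dense in $G$. We
take $x_0\in(\Z^d)^m$ whose stabiliser in $\Gamma$ is a lattice in its stabiliser
in $G$, and put $X=Gx_0$ and $Z=\Gamma x_0$. The Siegel transform of a function
$f$ on $X$ is
\[
F_f(g)=\sum_{x\in Z}f(gx),\qquad g\in G/\Gamma.
\]
Let $\mu$ be the invariant probability measure on $G/\Gamma$. We normalise the
invariant measure $\Vol_X$ on $X$ so that $\int F_f\,d\mu=\int f\,d\Vol_X$.

The \emph{Pl\"ucker vector} of a rational subspace $W$ is the wedge product of a
basis of $W\cap\Z^d$. A point of $Z$ is \emph{exceptional} if it lies in a rational
subspace of dimension $j$, where $0<j<d$ and $\theta(\wedge^jV)=m$, whose
Pl\"ucker vector belongs to $\cC(\wedge^jV)$.

\begin{thm}\label{linear}
Suppose that $H$ is the identity component of the stabiliser of a non-degenerate
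form $Q$ and a linear map $M:\R^d\to\R^s$, and that:
\begin{enumerate}
\item $Q|_{\ker M}$ is non-degenerate of signature $(p,q)$, where $p\ge q\ge1$
and $1\le m\le p-1$.
\item The $Q$-orthogonal projection to $\ker M$ of some point of $X$ has a
non-singular Gram matrix.
\item $R$ is compact, and $E=\{x\in X:(Q[x],Mx)\in R\}$ has positive measure, has
null boundary in $X$, and contains no exceptional point.
\end{enumerate}
Then $|Z\cap E_T|\sim\Vol_X(E_T)$ as $T\to\infty$, where $E_T=\{x\in E:\|x\|\le T\}$.
\end{thm}

There are no exceptional points if $m\le p-2$. When $Q$ is rational and
$G=SO(Q)^\circ$, the Theorem describes the values of $M$ on the representations of
a form in $m$ variables by $Q$. The setting of \cite{Sa} is the case $m=1$, $p\ge3$.

\subsection{A canonical form.}\label{canon}
In Theorems \ref{frames} and \ref{linear} we have $V=V'\oplus V''$, where
$V'=\ker M$ (with $M=0$ in Theorem \ref{frames}) and $V''$ is its $Q$-orthogonal
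complement. The group $H\cong SO(p,q)^\circ$ fixes $V''$ pointwise. Put $n=p+q$.
Choose a Euclidean structure with $V'\perp V''$ and an orthonormal basis of $V'$ in
which $Q(v)=\langle Jv,v\rangle$, where $J$ exchanges $e_i$ and $e_{-i}$ for
$1\le i\le q$ and fixes the other basis vectors. We take $K=H\cap O(V)$. For
$t\in\R^q$, let $a_t$ multiply $e_{\pm i}$ by $e^{\mp t_i}$ and fix the other basis
vectors. If $Y=\log a_t\in\fa^+$, then $|t_1|\ge\dots\ge|t_q|$ and
\begin{equation}\label{rho}
2\rho(Y)=\sum_i(n-2i)|t_i|=\sum_i c_i\,i(n-i-1),\qquad c_i=|t_i|-|t_{i+1}|,\quad t_{q+1}=0.
\end{equation}

\begin{lem}\label{theta}
For $0<j<d$ we have $\theta(\wedge^jV)\ge p-1$. If $V=V'$, then also
$\theta(\wedge^jV)\ge j-1$. If equality holds in the latter bound and the Pl\"ucker
vector of $W$ lies in $\cC(\wedge^jV)$, then $W^\perp\subset W$.
\end{lem}

\begin{proof}
We have $\omega_{\wedge^jV}(Y)\le\sum|t_i|=\sum c_ii$, and $n-i-1\ge p-1$ for
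$i\le q$. This gives the first claim. Now let $V=V'$ and $l=\min(j,d-j)$, so that
$\omega_{\wedge^jV}(Y)=\sum c_i\min(i,l)$. For $i\le q$,
\[
i(d-i-1)\ge(d-l-1)\min(i,l).
\]
This is strict for $i<l$, and for $i>l$ it says that $(i-l)(d-1-i-l)\ge0$. Hence
$\theta(\wedge^jV)\ge d-l-1\ge j-1$.

Suppose that equality holds. Then $l=d-j$, and a critical $Y$ has $c_i=0$ for
$i<l$. So the negative eigenspaces of $Y$ span a totally isotropic subspace $I$ of
dimension at least $l$. The Hodge isomorphism $\wedge^jV\to\wedge^lV$ of $Q$ sends
$W$ to $W^\perp$ and sends $(\wedge^jV)_Y$ into $\wedge^lI$. The contractions of an
element of $\wedge^lI$ with $\wedge^{l-1}V^*$ span a totally isotropic subspace.
This condition is Zariski closed and $H$-invariant, so it holds on the critical cone.
\end{proof}

\subsection{Equidistribution of measures.}
We return to a general $H$. Write $h\to\infty$ if the projection of $h$ to every
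simple factor of $\operatorname{Ad}H$ leaves all compact sets. Call a Borel set
$\Omega\subset X$ \emph{tame} if it is bounded in $V^m$ and, for some $\eta>0$,
\[
\sup_{h\in H}\int_KF_{1_\Omega}(hk)^{1+\eta}\,d\nu(k)<\infty .
\]

\begin{thm}\label{ergodic}
Suppose that, for every $Y\in\fa^+$, the sum of the positive eigenvalues of $Y$ on
$V$ is at most $2\rho(Y)/m$. Let $\Omega\subset X$ be a bounded Borel set such that
$H\Omega$ contains no exceptional point. Then $\Omega$ is tame. Moreover, for every
bounded, almost everywhere continuous $f$ on $X$ vanishing outside $\Omega$,
\[
\lim_{h\to\infty}\int_KF_f(hk)\,d\nu(k)=\int_Xf\,d\Vol_X .
\]
\end{thm}

\begin{rem}
With strict inequality, the hypothesis is the analogue of Weil's criterion for the
convergence of theta integrals \cite{We}. The critical case of equality includes,
with $m=1$, the signatures $(2,1)$ and $(2,2)$, the action of $SL_n\times SL_n$ on
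matrices, and all adjoint representations. For $m\ge p$, Theorem \ref{frames} lies
outside this range, and its proof makes use of primitivity.
\end{rem}

\section{The upper bounds.}\label{upper}

In this section we prove Theorem \ref{main}. All representations carry inner
products for which $K$ is orthogonal and $\fa$ is symmetric. Put $A^+=\exp\fa^+$.
Let $N$ and $\bar N$ be the unipotent subgroups belonging to the positive and
negative roots. Since $H=KA^+K$, we may take $h=a\in A^+$. We write $H_i$ for the
simple factors of $H$ and $Y_i$ for the components of $Y=\log a$. Implied constants
never depend on $a$, $\eps$ or $\delta$.

Taking norms shows that a real algebraic extension of a Diophantine field is
Diophantine. So we may assume that our field $\F$ is real closed. Then the simple
factors of $H$, and some $H$-conjugate of $\fa$, are defined over $\F$. We use the
Diophantine condition in the following form: if $U_1\subset\R^l$ is a subspace
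defined over $\F$, then for some $A>0$,
\begin{equation}\label{liou}
\dist(w,U_1)\gg|w|^{-A}\qquad\text{for all }w\in\Z^l\setminus U_1 .
\end{equation}

\subsection{Spherical and horospherical averages.}
Let $B\subset N$ be the unit ball in exponential coordinates, and let $|\cdot|$
denote normalised Lebesgue measure on $B$.

\begin{lem}\label{markov}
There is a compact symmetric set $\cK\subset H$ such that, for $a,a_1,a_2\in A^+$
and Borel sets $S\subset H$ and $S'\subset H\times H$,
\begin{align}
\nu\{k:ak\in S\}&\le\sup_{k\in K}|\{u\in B:auk\in\cK S\}|,\label{KN}\\
\nu\{k:(a_1k,a_2a_1k)\in S'\}&\ll
(\nu\times\nu)\{(k_1,k_2):(a_1k_1,a_2k_2a_1k_1)\in(\cK\times\cK)S'\}.\label{KK}
\end{align}
\end{lem}

\begin{proof}
Let $\bar P$ be the minimal parabolic subgroup containing $\bar N$. For $a\in A^+$,
the maps $b\mapsto aba^{-1}$ on $\bar P$ and $u\mapsto a^{-1}ua$ on $N$ send
bounded sets to uniformly bounded sets. Write $u\in N$ as $b\,\kappa(u)$ with
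$b\in\exp(\fa)\bar N$ and $\kappa(u)\in K$. If $u$ is bounded, then $a\kappa(u)$ and
$au$ differ by a bounded factor on the left. Replacing $k$ by $\kappa(u)k$ and
averaging over $u\in B$ gives \eqref{KN}.

Every $k_2$ in a fixed neighbourhood of $1\in K$ equals $bu$ with $b\in\bar P$ and
$u\in N$ bounded. Put $\kappa=\kappa(a_1^{-1}ua_1)$. Up to bounded factors on the
left, $a_1\kappa$ equals $ua_1$ and hence $a_1$. In the same sense $a_2a_1\kappa$
equals $a_2ua_1$ and hence $a_2k_2a_1$. Substituting $k=\kappa k_1$ and averaging
over $k_2$ gives \eqref{KK}.
\end{proof}

\begin{lem}\label{expand}
Let $U$ be a representation, $I$ a nonempty set of simple factors, and $U^I$ the
space of vectors fixed by all of them. There is $c>0$ such that, for $v\in U$ and
$a\in A^+$,
\[
\sup_{u\in B}|auv|\gg|v|+\exp\Big(c\min_{i\in I}|Y_i|\Big)\dist(v,U^I).
\]
\end{lem}

\begin{proof}
We may assume that $U$ is irreducible. Let $\lambda$ be its highest restricted
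weight and $\pi$ the projection to that weight space. The $\bar N$-translates of
this space span $U$, so $u\mapsto\pi(uv)$ is a nonzero polynomial when $v\ne0$. By
compactness, $\sup_B|auv|\gg e^{\lambda(Y)}|v|$. Finally $\lambda(Y)\ge0$, and
$\lambda(Y)\ge c|Y_i|$ if $H_i$ acts nontrivially.
\end{proof}

For polynomial maps $\phi$ of bounded degree on $N$ we need two known facts, each
valid with some $\alpha>0$. The first is the Remez inequality
\begin{equation}\label{remez}
|\{u\in B:|\phi(u)|\le\eps\sup\nolimits_B|\phi|\}|\ll\eps^\alpha\qquad(\phi\neq0).
\end{equation}
The second is a case of the theorem of D. Kleinbock and Margulis
\cite[Theorem 5.2]{KM}. If $\phi$ takes values in $GL_l(\R)$, and
$\sup_B|\phi(u)w|\gg1$ for all nonzero decomposable $w\in\wedge^j\Z^l$ and all
$1\le j\le l$, then
\begin{equation}\label{KMeq}
|\{u\in B:\phi(u)\Z^l\text{ has a nonzero vector of length at most }\eps\}|\ll\eps^\alpha .
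\end{equation}

\subsection{The estimate for a single vector.}

\begin{prop}\label{single}
Let $U$ be a representation, let $s$ be a real number with $0<s\le\theta(U)$, and
let $\iota>0$. For all $a\in A^+$ and $v\ne0$,
\[
\int_K|akv|^{-s}\,d\nu(k)\ll_\iota e^{\iota|\log a|}|v|^{-s}.
\]
In particular, $\nu\{k:|akv|\le\eps|v|\}\ll_\iota e^{\iota|\log a|}\eps^s$.
\end{prop}

Define $\mathbf I(h)\in\fa$ by $h\in K\exp(\mathbf I(h))\bar N$.

\begin{lem}\label{spherical}
If $\xi\in\fa^*$ is dominant and $\xi\le2\rho$ on $\fa^+$, then
$\int_Ke^{\xi(\mathbf I(ak))}d\nu(k)\le1$ for all $a\in A^+$.
\end{lem}

\begin{proof}
The integral is Harish-Chandra's spherical function with parameter $\xi-\rho$. As a
function of the parameter it is convex, invariant under the Weyl group, and equal
to $1$ at $-\rho$. So it is at most $1$ on the convex hull of the Weyl orbit of
$\rho$ (cf.\ \cite{HJ}). It therefore suffices to find, for each $Y\in\fa$, a Weyl
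group element $w$ with $\xi(Y)\le(\rho+w\rho)(Y)$.

Let $\bar Y$ be the point of $\fa^+$ nearest to $Y$, and let $\Pi$ be the set of
simple roots vanishing at $\bar Y$. Then $\bar Y-Y$ is a nonnegative combination of
the coroots of $\Pi$. Let $w$ be the longest element of the Weyl group of $\Pi$.
The functional $\rho+w\rho$ is the sum of the positive roots outside the span of
$\Pi$, and it vanishes on those coroots. Therefore
$\xi(Y)\le\xi(\bar Y)\le2\rho(\bar Y)=(\rho+w\rho)(\bar Y)=(\rho+w\rho)(Y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{single}]
On the symmetric space $K\backslash H$, with distance $\mathbf d$, the function
$f(Kh)=s\log|hv|$ is smooth, convex and Lipschitz, with Lipschitz constant
independent of $v$. For $r\ge1$ consider its Moreau--Yosida regularisation
\[
f_r(y)=\min_z\Big(f(z)+\frac{\mathbf d(y,z)^2}{2r}\Big).
\]
It satisfies $f-O(r)\le f_r\le f$.

Let $z$ attain the minimum for $y$, and let $y'$ satisfy $\mathbf d(y,y')\le L$.
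Nonpositive curvature gives strong convexity of the minimised function, and also
Reshetnyak's quadruple inequality (see \cite[Chapters 1--2]{Ba}). These say that,
for every $z'$,
\begin{align*}
f(z')+\mathbf d(y,z')^2/2r&\ge f_r(y)+\mathbf d(z,z')^2/2r,\\
\mathbf d(y',z')^2-\mathbf d(y,z')^2&\ge\mathbf d(y',z)^2-\mathbf d(y,z)^2-2L\,\mathbf d(z,z').
\end{align*}
Divide the second inequality by $2r$, add it to the first, and minimise over $z'$.
Using $\mathbf d(z,z')^2-2L\,\mathbf d(z,z')\ge-L^2$, we obtain
\begin{equation}\label{MY}
f_r(y')\ge f_r(y)+\frac{\mathbf d(y,z)}r\big(\mathbf d(y',z)-\mathbf d(y,z)\big)-\frac{L^2}{2r}.
\end{equation}

Take $y=K$, write $z=K\exp(rY_0)k_0$ with $Y_0\in\fa^+$ and $k_0\in K$, and put
$\xi=\langle Y_0,\cdot\rangle$. For $Y\in\fa^+$, the derivative of $f$ along the
curve $u\mapsto K\exp(rY_0+uY)k_0$ is at least $-s\omega_U(Y)$. The minimality of
$z$ therefore gives $\xi(Y)\le s\omega_U(Y)\le2\rho(Y)$. So Lemma \ref{spherical}
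applies to $\xi$, and $|Y_0|\ll1$.

The difference $\mathbf d(y',z)-\mathbf d(y,z)$ is at least the value at $y'$ of
the Busemann function of the ray from $y$ through $z$. For $y'=Kh$, this value
multiplied by $|Y_0|$ is $-\xi(\mathbf I(hk_0^{-1}))$. Thus \eqref{MY} gives
\[
f_r(Kh)\ge f_r(K)-\xi(\mathbf I(hk_0^{-1}))-L^2/2r\qquad\text{if }\mathbf d(K,Kh)\le L .
\]
Replacing $v$ by a translate, we get the same inequality around any other point.

Now fix $L\ge1$, take $r=L^2$, and put $\phi(h)=e^{-f_r(Kh)}$. We have shown that
$\phi(ch)\ll\phi(h)$ for $c\in\cK$, uniformly in $L$, and that
\[
\int_K\phi(akh)\,d\nu(k)\le e^{1/2}\phi(h)\qquad\text{if }|\log a|\le L .
\]
Write a general $a\in A^+$ as a product of $l\le1+|\log a|/L$ equal factors of this
size. Applying \eqref{KK} repeatedly to the level sets of $\phi$ gives
\[
\int_K|akv|^{-s}d\nu\le\int_K\phi(ak)\,d\nu\le C^l\phi(1)\le C^le^{O(L^2)}|v|^{-s},
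\]
with $C$ independent of $L$. It remains to choose $L\ge(\log C)/\iota$.
\end{proof}

\subsection{Integer vectors near an invariant subspace.}

\begin{prop}\label{rare}
Let $H$ act on $U=\R^l$ by a representation whose differential is defined over
$\F$. Let $U_1$ be an invariant subspace defined over $\F$. There is $\kappa>0$
such that, for $a\in A^+$ and $0<\delta<1$,
\[
\nu\{k:|akw|\le\delta^{-\kappa}\text{ and }\dist(akw,U_1)\le\delta
\text{ for some }w\in\Z^l\setminus U_1\}\ll\delta^\kappa .
\]
\end{prop}

\begin{proof}
We use induction on the number of simple factors. For the trivial group the claim
follows from \eqref{liou}. Let $\kappa_0\le1$ be valid for each product of all but
one of the factors. Choose $\kappa_1>0$ so that $e^{|Y_i|}\le\delta^{-\kappa_1}$
implies $\|\exp(\pm Y_i)\|\le\delta^{-\kappa_0/4}$ on $U$. Suppose that
$e^{|Y_i|}\le\delta^{-\kappa_1}$ for some $i$. Then we remove the $i$th factor of
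$ak$ and apply the induction hypothesis with $\delta^{1/2}$ in place of $\delta$.
This proves the bound for any $\kappa\le\kappa_0/4$.

So assume that $e^{|Y_i|}>\delta^{-\kappa_1}$ for all $i$. After dividing by the
largest rational invariant subspace of $U_1$, we may assume that $U_1$ contains no
nonzero rational invariant subspace. Let $z$ act as $1$ on $U_1$ and as
$\delta^{-1}$ on an invariant complement, so that $z$ commutes with $H$. We claim
that, for some $c'>0$,
\begin{equation}\label{claim}
\sup_{u\in B}|zauk\,w|\gg\delta^{-c'}
\end{equation}
for all $k\in K$ and all nonzero decomposable $w\in\wedge^j\Z^l$, $1\le j\le l$.

The eigenvalues of $z$ are at least $1$. So Lemma \ref{expand} gives \eqref{claim}
if $|w|\ge\delta^{-c'}$. Suppose that $|w|<\delta^{-c'}$. If $w$ is not fixed by
$H$, then by \eqref{liou} its distance from the fixed space is $\gg\delta^{c'A}$.
Lemma \ref{expand} then bounds the supremum below by a multiple of
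$\delta^{-c\kappa_1+c'A}$. If $w$ is fixed, it represents a rational invariant
subspace, so $w\notin\wedge^jU_1$. Then
$|zw|\gg\delta^{-1}\dist(w,\wedge^jU_1)\gg\delta^{-1+c'A}$. This proves
\eqref{claim} for small $c'$.

For $k$ in the set to be estimated, $zak\Z^l$ has a nonzero vector of length
$\ll\delta^{-\kappa}$. Apply \eqref{KN}, and then \eqref{KMeq} with
$\phi(u)=\delta^{c'/l}zauk$. The measure is $\ll\delta^{\alpha(c'/l-\kappa)}$,
which suffices for small $\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
Write $\cC=\cC(V)$. Let $\lambda_1(h)\le\dots\le\lambda_d(h)$ be the successive
minima of $h\Z^d$, and put
\[
\beta_j=(\lambda_1\cdots\lambda_j)^{1/j},\qquad\gamma_j=\lambda_{j+1}/\lambda_j,\qquad
\lambda^*(h)=\inf\{|hv|:v\in\Z^d\setminus\cC\}.
\]
Then $\beta_1\le\dots\le\beta_d\asymp1$. If $\gamma_j(h)>1$, the integer vectors
with $|hv|<\lambda_{j+1}(h)$ span a subspace $W_j(h)$ of dimension $j$. By
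Minkowski's second theorem its Pl\"ucker vector $w$ satisfies
$|hw|\asymp\beta_j(h)^j$. A nonzero polynomial of degree at most $D$ cannot vanish
on $\{0,\dots,D\}^j$. Hence there is a constant $C_*\ge1$ such that
\begin{equation}\label{star}
W_j(h)\not\subset\cC\quad\Longrightarrow\quad\lambda^*(h)\le C_*\lambda_j(h).
\end{equation}
The converse holds when $\gamma_j(h)>C_*$.

Let $\tau_j$ be the supremum of those $\tau$ for which
\[
\sup_{a\in A^+}\nu\{k:\beta_j(ak)\le\eps\}\ll\eps^\tau\qquad(0<\eps<1).
\]
Define $\tau_j^*$ in the same way, with the extra condition
$\lambda^*(ak)\le C_*\lambda_j(ak)$. By \eqref{KN}, \eqref{KMeq} and Lemma
\ref{expand}, we have $0<\tau_1\le\dots\le\tau_d=\tau^*_d=\infty$. For $0<j<d$
define $\sigma_j$ and $\sigma_j^*$ by
\[
\frac{2j}{\sigma_j}=\frac{j-1}{\tau_{j-1}}+\frac{j+1}{\tau_{j+1}},\qquad
\frac{2j}{\sigma_j^*}=\frac{j-1}{\tau_{j-1}}+\frac{j+1}{\tau^*_{j+1}},
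\]
omitting the first terms on the right when $j=1$. We have the identity
$\beta_{j-1}^{j-1}\beta_{j+1}^{j+1}=\gamma_j\beta_j^{2j}$. If its right side is
$\ll\eps^{2j}$, split the exponent $2j$ in proportion to the two terms defining
$\sigma_j$. One of the two factors on the left is then bounded by the corresponding
power of $\eps$. Hence, for fixed $C$ and $\sigma<\sigma_j$,
\begin{equation}\label{source}
\sup_{a\in A^+}\nu\{k:\gamma_j(ak)\le C,\ \beta_j(ak)\le\eps\}\ll\eps^\sigma .
\end{equation}
With the extra condition $\lambda^*\le C_*\lambda_j$, which implies
$\lambda^*\le C_*\lambda_{j+1}$, the same bound holds for $\sigma<\sigma_j^*$.

\begin{prop}\label{key}
Let $0<j<d$. Then $\tau_j\ge\min(\theta,\sigma_j)$. If $\sigma_j^*>\theta$, then
$\tau_j^*>\theta$.
\end{prop}

\begin{proof}
Put $U=\wedge^jV$. Since $\omega_U\le j\omega_V$, we have $\theta(U)\ge\theta/j$.
We prove both assertions together, and call the second one the starred case.
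Throughout, $\eps$ is small and $\iota>0$ is arbitrarily small.

\smallskip
\noindent\emph{Step 1. An auxiliary representation.}
Let $\cC_j\subset U$ be the Zariski closure of the union of the sets
$H\wedge^j(V_Y)$, where $Y$ is critical for $V$. All contractions of an element of
$\cC_j$ with $\wedge^{j-1}V^*$ lie in $\cC$. So the Pl\"ucker vector $w$ of a
subspace $W\not\subset\cC$ is not in $\cC_j$. Suppose that the cone $\cC_j$ is cut
out by forms of degree $D$. Let $P=\Sym^DU$, and let $P_1$ be the span of the $D$th
powers of the elements of $\cC_j$. Then $P_1$ is invariant and defined over $\F$, and
\begin{equation}\label{notin}
W\not\subset\cC\quad\Longrightarrow\quad w^D\notin P_1 .
\end{equation}
We have $\omega_{P/P_1}\le jD\,\omega_V$. If $Y$ is critical for $V$, this
inequality is strict at $Y$, because the eigenspace of $Y$ in $P$ for the value
$-jD\,\omega_V(Y)$ is $\Sym^D\wedge^j(V_Y)\subset P_1$. By compactness there is
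therefore a real number $\theta'>\theta$ with $\theta(P/P_1)\ge\theta'/jD$.

\smallskip
\noindent\emph{Step 2. The last time without a gap.}
Let $L=A_2\log(1/\eps)$, where the constant $A_2$ is chosen in Step 5. Write
$\log a=Y'+Y''$, where $Y_i''$ is the nonnegative multiple of $Y_i$ of length
$\min(|Y_i|,L)$. Subdivide the segment from $\exp Y'$ to $a$ by points
$a_0=\exp Y',a_1,\dots,a_\ell=a$, with $\ell\ll L$ and steps of length at most $1$.
Enlarge $\cK$ so that it contains all such steps. Fix $C_0>C_*$ so large that
$\gamma_j(h)>C_0$ implies $\gamma_j(ch)>1$ and $W_j(ch)=W_j(h)$ for all $c\in\cK$.

Consider those $k$ with $\beta_j(ak)\le\eps$, and in the starred case with
$\lambda^*(ak)\le C_*\lambda_j(ak)$ as well. The part where $\gamma_j(ak)\le C_0$
is controlled by \eqref{source}. Otherwise let $i$ be the least index such that
$\gamma_j(a_{i'}k)>C_0$ for all $i'\ge i$. Then $W_j(a_ik)=W_j(ak)$, and
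$\gamma_j(a_ik)\ll1$ if $i\ge1$.

There are $O(\log(1/\eps))$ values of $i$, so we may fix one. Put $b=aa_i^{-1}\in A^+$,
so that $|\log b|\ll\log(1/\eps)$. By \eqref{KK} it suffices to estimate the measure
of the pairs $(k_1,k_2)$ with the following properties. The point $h=a_ik_1$ has
$\gamma_j(h)>1$. If $w$ is the Pl\"ucker vector of $W_j(h)$ and $v=hw$, then
\begin{equation}\label{event}
|bk_2v|\ll\eps^j .
\end{equation}
Moreover $\gamma_j(h)\ll1$ if $i\ge1$, and $W_j(h)\not\subset\cC$ in the starred
case. The vector $v$ is determined up to sign by $k_1$, and
$|v|\asymp\beta_j(h)^j\ll1$. By Proposition \ref{single}, for each $k_1$,
\begin{equation}\label{cond}
\nu\{k_2:\eqref{event}\text{ holds}\}\ll\eps^{-\iota}\min\big(1,\eps/\beta_j(h)\big)^\theta .
\end{equation}

\smallskip
\noindent\emph{Step 3. The gain in the starred case.}
Choose $\eta_1>0$ with $\theta'(1-\eta_1/jD)>\theta$. Let $\kappa$ be given by
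Proposition \ref{rare} for $P_1\subset P$, and choose $0<\eta_2<1$ with
$\eta_2\theta<\kappa\eta_1$. We show that, in the starred case, the pairs with
$\beta_j(h)\ge\eps^{\eta_2}$ have measure $\ll\eps^{\theta+\eta}$ for some $\eta>0$.

If $\dist(v^D,P_1)>\eps^{\eta_1}$, apply Proposition \ref{single} to the image of
$v^D$ in $P/P_1$. The $k_2$ satisfying \eqref{event} then have measure
$\ll\eps^{\theta'(1-\eta_1/jD)-\iota}$. On the other hand, by \eqref{notin} and
Proposition \ref{rare}, the $k_1$ with $\dist(v^D,P_1)\le\eps^{\eta_1}$ have measure
$\ll\eps^{\kappa\eta_1}$. By \eqref{cond} they contribute
$\ll\eps^{\kappa\eta_1+(1-\eta_2)\theta-\iota}$. Both exponents exceed $\theta$ for
small $\iota$.

\smallskip
\noindent\emph{Step 4. The case $i\ge1$.}
Decompose dyadically according to $\beta_j(h)\asymp y$, where $\eps\le y\ll1$,
including all smaller values in the range $y=\eps$. By \eqref{source} and
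\eqref{cond}, each range contributes
\[
\ll\eps^{-\iota}y^\sigma(\eps/y)^\theta
\]
for any $\sigma<\sigma_j$. The sum is $\ll\eps^{\min(\sigma,\theta)-2\iota}$. In the
starred case, \eqref{star} allows us to take $\theta<\sigma<\sigma_j^*$. The ranges
with $y\ll\eps^{\eta_2}$ then contribute
$\ll\eps^{\theta+\eta_2(\sigma-\theta)-2\iota}$, and Step 3 covers the others.

\smallskip
\noindent\emph{Step 5. The case $i=0$.}
Let $I$ be the set of simple factors in which $\log a$ has length greater than $L$.
Then $a_0$ lies in their product. Put $U^I=U$ if $I$ is empty. If $w\in U^I$, then
$|v|=|w|\gg1$. So \eqref{cond} gives the bound $\eps^{\theta-\iota}$, and in the
starred case Step 3 applies.

Suppose that $w\notin U^I$. By Proposition \ref{rare} there is a constant $A_1$,
independent of $A_2$, such that the $k_1$ with $\dist(v,U^I)\le\eps^{A_1}$ have
measure $\ll\eps^{\theta+1}$. For the other $k_1$, note that $b=\exp Y''$. Lemma
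\ref{expand} gives $\sup_B|bukv|\gg\eps^{A_1-cA_2}$ for every $k\in K$. By
\eqref{KN} and \eqref{remez}, the $k_2$ satisfying \eqref{event} have measure
$\ll\eps^{\alpha(cA_2-A_1)}$. We choose $A_2$ so that this exponent is at least
$\theta+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\tau_1<\theta$, and let $j<d$ be the largest index with
$\tau_j=\tau_1$. Since $\tau_{j+1}>\tau_1>0$, we have $\sigma_j>\tau_1$. Proposition
\ref{key} then gives $\tau_j>\tau_1$, a contradiction. Hence $\tau_j\ge\theta$ for
all $j$, which proves (I).

It follows that $\tau^*_{j+1}>\theta$ implies $\sigma_j^*>\theta$, and hence
$\tau_j^*>\theta$. By downward induction, $\tau_j^*>\theta$ for all $j$. Now suppose
that $\lambda^*(h)\le\eps$ with $\eps$ small. Let $j<d$ be the number of successive
minima not exceeding $\lambda^*(h)$. Then $\beta_j(h)\le\eps$ and
$W_j(h)\not\subset\cC$, so $\lambda^*(h)\le C_*\lambda_j(h)$ by \eqref{star}. This
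proves (II).
\end{proof}

\section{Ergodic Theorems.}\label{erg}

For bounded functions we rely on the following consequence of Ratner's measure
classification, due to N. Shah \cite[Theorem 1.4]{Sh}.

\begin{thm}\label{shah}
Let $a_i\in A^+$ be a sequence on which each simple root is either bounded or tends
to infinity. Suppose that $U^+=\{u\in H:a_i^{-1}ua_i\to1\}$ lies in no proper closed
normal subgroup of $H$. Let $y\in G/\Gamma$ have dense $H$-orbit, and let $\lambda$
be an absolutely continuous probability measure on $U^+$. Then
$\int\phi(a_iuy)\,d\lambda(u)\to\int\phi\,d\mu$ for all $\phi\in C_c(G/\Gamma)$.
\end{thm}

\begin{prop}\label{limit}
Let $\Omega$ be tame and let $h_i\to\infty$. Let $f_i$ and $f$ be uniformly bounded
Borel functions on $K\times X$ which vanish outside $K\times\Omega$. Suppose that,
for almost every $(k,\xi)$, we have $f_i(k_i,\xi_i)\to f(k,\xi)$ whenever
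$(k_i,\xi_i)\to(k,\xi)$. Then $f$ is integrable and
\[
\int_K\sum_{x\in Z}f_i(k,h_ikx)\,d\nu(k)\longrightarrow\int_K\int_Xf\,d\Vol_X\,d\nu .
\]
\end{prop}

\begin{proof}
We first show that the law of $(k,h_ik\Gamma)$ tends to $\nu\times\mu$. By the
Cartan decomposition and passage to subsequences, we may assume that $h_i=a_i$ is as
in Theorem \ref{shah}. Take $\lambda$ supported near $1$, and replace $k$ by
$\kappa(u)k$ as in Lemma \ref{markov}. The point $(\kappa(u)k,a_i\kappa(u)k\Gamma)$
is uniformly close to $(k,a_iuk\Gamma)$. So the claim follows from Theorem
\ref{shah}, applied to each $y=k\Gamma$, and dominated convergence.

The sums $\sum_xf_i(k,gx)$ are locally finite, uniformly in $i$. At
$\nu\times\mu$-almost every point they therefore converge to $\sum_xf(k,gx)$ in the
sense of the hypothesis. By the continuous mapping theorem, the integrands in the
statement converge in distribution to $\sum_xf(k,gx)$. They are uniformly integrable
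because $\Omega$ is tame, so their means converge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
By Proposition \ref{limit} it suffices to prove tameness. Suppose that all vectors
occurring in points of $\Omega$ have length at most $C$. Given $h$, let $W$ be the
span of $\{v\in\Z^d:|hv|\le C\}$. Let $j$ be its dimension and $w$ its Pl\"ucker
vector. By Minkowski's second theorem there are $\ll|hw|^{-1}$ such $v$, so
\begin{equation}\label{lip}
F_{1_\Omega}(h)\ll|hw|^{-m}.
\end{equation}
This is bounded if $j=d$. For $0<j<d$, the hypothesis gives $\theta(\wedge^jV)\ge m$.
If $F_{1_\Omega}(h)\neq0$, then a point of $Z\cap H\Omega$ lies in $W$. So either
$\theta(\wedge^jV)>m$ or $w\notin\cC(\wedge^jV)$. Apply Theorem \ref{main} to
$\wedge^jV$, using (I) in the first case and (II) in the second. We get
$\nu\{k:F_{1_\Omega}(hk)>y\}\ll y^{-1-\eta}$ for some $\eta>0$, uniformly in $h$.
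\end{proof}

For primitive tuples we need one more bound.

\begin{lem}\label{bases}
A Euclidean lattice $\Lambda$ of rank $m$ and covolume $1/y$ has
$O_C\big((y\log(2+y))^{m-1}\big)$ bases consisting of vectors of length at most $C$.
\end{lem}

\begin{proof}
For such a basis, let $b_i$ be the distance from $x_i$ to the span of
$x_1,\dots,x_{i-1}$. Then $b_i\le C$ and $\prod b_i=1/y$. So there are
$O(\log^{m-1}(2+y))$ possibilities for the dyadic sizes of the $b_i$, and we fix one.

Given $x_1,\dots,x_{i-1}$, project $\Lambda$ orthogonally along their span. The image
has covolume $\asymp(yb_1\cdots b_{i-1})^{-1}$. Its successive minima are $\ll1$, and
if $x_i$ exists the first of them is $\ll b_i$. Hence it has
$\ll b_i\cdot yb_1\cdots b_{i-1}$ vectors of length $\ll b_i$. Each of these has
$\ll(b_1\cdots b_{i-1})^{-1}$ lifts of length at most $C$. So there are $\ll yb_i$
choices for $x_i$, and $\ll y^m\prod b_i\asymp y^{m-1}$ choices in all.
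\end{proof}

\begin{prop}\label{tameframes}
In the setting of Theorem \ref{frames}, let $G=SL_d(\R)$, let $Z$ be the set of
primitive $m$-tuples, and let $X$ be the set of linearly independent $m$-tuples.
Then every bounded Borel subset $\Omega$ of $\{x\in X:Q[x]\in R\}$ is tame.
\end{prop}

\begin{proof}
Define $W$, $j$ and $w$ as in the proof of Theorem \ref{ergodic}. We may suppose
that $F_{1_\Omega}(h)\ne0$, so that $j\ge m$, and that $j<d$. By Lemma \ref{theta},
$\theta(\wedge^jV)\ge j-1$.

If $j\ge m+2$, then $\theta(\wedge^jV)>m$, and we use \eqref{lip} and Theorem
\ref{main}(I). If $j$ is $m$ or $m+1$, condition \eqref{exc} and Lemma \ref{theta}
show that either $\theta(\wedge^jV)>j-1$ or $w\notin\cC(\wedge^jV)$. By Theorem
\ref{main}, the set of $k$ for which some such $w$ has $|hkw|\le\eps$ has measure
$\ll\eps^{j-1+\eta}$. In both of these cases
$F_{1_\Omega}(h)\ll_\iota|hw|^{-(j-1)-\iota}$. For $j=m+1$ this follows from
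\eqref{lip}. For $j=m$ it follows from Lemma \ref{bases}, since a primitive tuple in
$W$ is then a basis of $W\cap\Z^d$. So $F_{1_\Omega}(hk)$ again has a tail exponent
greater than $1$, uniformly in $h$.
\end{proof}

\section{Proof of Theorems \ref{frames} and \ref{linear}.}\label{count}

For Theorem \ref{frames}, take $G$, $X$ and $Z$ as in Proposition \ref{tameframes},
and put $E=\{x\in X:Q[x]\in R\}$. Since $Q$ is irrational, $H\Gamma$ is dense in $G$
by Ratner's theorem (see \cite{Ra,BP}). By Siegel's formula \cite{Si}, $\Vol_X$ is
Lebesgue measure divided by $\zeta(d)\cdots\zeta(d-m+1)$. The Gram map is a
submersion on $X$, so $E$ has positive measure and null boundary.

In both Theorems, then, $E$ is an $H$-invariant set of positive measure with null
boundary. Its bounded subsets are tame, by Proposition \ref{tameframes}, or by Lemma
\ref{theta} and Theorem \ref{ergodic}. By Proposition \ref{limit} they have finite
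measure. We use the notation of Section \ref{canon}, put $r=\min(m,q)$, and regard
tuples as $d\times m$ matrices.

\subsection{Reduction to a bounded set.}
Let $\mathcal T$ be the set of $t\in\R^q$ with $|t_1|\ge\dots\ge|t_r|$ and $t_i=0$
for $i>r$. Give it the measure $d\tau=\exp(\sum(n-2i)|t_i|)\,dt_1\cdots dt_r$, and put
\[
D_T=\tau\{|t_1|\le\log T\}\asymp
\begin{cases}T^{r(n-r-1)}&\text{if }2r<n,\\ T^{r(n-r-1)}\log T&\text{if }2r=n.\end{cases}
\]
Let $\cS=\{a_tk:t\in\mathcal T,\ k\in K\}$, and let $\sigma$ be the image of
$\tau\times\nu$ on $\cS$.

Let $\cK$ be any compact neighbourhood of $1$ in $H$. For $a\in A^+$, the Cartan
integration formula shows that $\cK aK$ has Haar measure $\asymp e^{2\rho(\log a)}$.
Hence
\begin{equation}\label{stab}
\nu(K\cap a^{-1}\cK a)\asymp_{\cK}e^{-2\rho(\log a)} .
\end{equation}
Multiplication by an element of $\cK$ changes the $|t_i|$ by a bounded amount. So
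\eqref{rho} and \eqref{stab} give
\begin{equation}\label{sig}
\sigma(\cK h)\asymp_{\cK}1\qquad\text{for }h\in\cS .
\end{equation}

\begin{lem}\label{reduce}
If $T\ge1$ and $x\in E_T$, then there is $a_tk\in\cS$ with $|a_tkx|\ll1$ and
$e^{|t_1|}\ll T$.
\end{lem}

\begin{proof}
The $V''$-component of $x$ is bounded, and so is the Gram matrix of its
$V'$-component $x'$. We work in the $J$-invariant space $V_0$ spanned by the columns
of $x'$ and $Jx'$. Put
\[
S=x'x'^{\top}+T^{-2}I,\qquad S^*=JS^{-1}J .
\]
The columns of $(x',T^{-1}I)$ have a bounded Gram matrix. So
$\|S^{1/2}JS^{1/2}\|\le C$ for a constant $C$, which means that $S\le C^2S^*$.

Let $P$ be the geometric mean of the positive matrices $S$ and $S^*$. The geometric
mean is symmetric, monotone and homogeneous, and it commutes with inversion and with
orthogonal conjugation \cite[Chapter 4]{Bh}. Hence
\[
JP^{-1}J=P,\qquad C^{-1}S\le P\le CS^*\le CT^2I .
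\]
Let $h$ equal $P^{-1/2}$ on $V_0$ and the identity on its orthogonal complement.
Then $h$ is a positive definite element of $H$, with $|hx|\ll1$ and
$\|h^{-1}\|\ll T$. Its expanding eigenspaces span a totally isotropic subspace of
$V_0$. This subspace has dimension at most $r$, since each eigenspace of $J$ in $V_0$
has dimension at most $m$. Thus $h=k^{-1}a_tk$ with $t\in\mathcal T$ and $k\in K$.
\end{proof}

For $\xi\in V^m$, let $g(\xi)$ be the minimum, over all choices of signs, of the
$r$th singular value of the matrix formed by the rows $\pm1,\dots,\pm r$ of $\xi$,
one row being taken from each pair.

\begin{lem}\label{generic}
The set $\{g=0\}$ is null in $X$. Moreover, suppose that $h,h'\in\cS$ and $x\in V^m$,
and that both $\xi=hx$ and $\xi'=h'x$ satisfy $|\cdot|\le C$ and $g\ge\delta>0$. Then
$h'h^{-1}$ lies in a compact set depending only on $C$ and $\delta$.
\end{lem}

\begin{proof}
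The manifold $X$ is connected and analytic. So for each choice of signs it suffices
to find one point at which those rows are independent. By hypothesis, the
$V'$-components of the columns of some point of $X$ span a non-degenerate space of
dimension $m$. Choose in it a non-degenerate subspace of dimension $r$, represented
by $w\in\wedge^rV'$. If $2r<n$, then $\wedge^rV'$ is irreducible. If $2r=n$, it is
the sum of two inequivalent irreducibles, whose decomposable vectors represent
totally isotropic subspaces. In both cases $Hw$ spans $\wedge^rV'$, so the relevant
coordinate of some $hw$ is nonzero. This proves the first claim.

For the second claim we may ignore $V''$. Write $h=a_tk$ and $h'=a_{t'}k'$, and put
$u=k'k^{-1}$. Let $\Delta=\max(a_t^{-1},I)$, taken entrywise, and
$\bar\Delta=J\Delta J$, so that $a_t=\bar\Delta\Delta^{-1}$. Define $\Delta'$ and
$\bar\Delta'$ similarly. Let $\Sigma$ be the set of the $r$ indices
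$\operatorname{sign}(t_i)\,i$, $i\le r$, with either sign if $t_i=0$. Then $\Delta$
is the identity outside $\Sigma$.

Put $y=a_t^{-1}\xi$. The matrix $\Delta^{-1}y$ is bounded, and its rows in $\Sigma$
are those of $\xi$. Since $g(\xi)\ge\delta$, it follows that
$yy^\top+I\asymp\Delta^2$ as quadratic forms. Likewise
$u(yy^\top+I)u^\top\asymp\Delta'^2$. So $\Delta'^{-1}u\Delta$ and its inverse are
bounded. Conjugating by $J$ and taking the inverse transpose, we see that
$\bar\Delta'u\bar\Delta^{-1}$ is bounded. Hence the columns outside $\Sigma$ of
\[
h'h^{-1}=\Delta'^{-1}(\bar\Delta'u\bar\Delta^{-1})\Delta
\]
are bounded. Finally $h'h^{-1}\xi=\xi'$ is bounded, and the rows of $\xi$ in $\Sigma$
form a matrix with a bounded right inverse. So the columns in $\Sigma$ are bounded too.
\end{proof}

\subsection{Volume estimates.}
By Lemma \ref{reduce} and \eqref{sig}, there is a constant $C$ such that, with
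$\Omega=\{\xi\in E:|\xi|\le C\}$,
\begin{equation}\label{cover}
\int_{|t_1|\le\log T+C}\int_K1_\Omega(a_tkx)\,d\nu\,d\tau\gg1\qquad\text{for all }x\in E_T .
\end{equation}
Integrating over $x$ gives
\begin{equation}\label{volup}
\Vol_X(E_T)\ll D_T\Vol_X(\Omega).
\end{equation}
In particular $\Vol_X(\Omega)>0$.

Fix a small $\delta>0$. Choose a Lipschitz function $\chi:V^m\to[0,1]$ which equals
$1$ on $\{|\xi|\le2C,\ g\ge\delta/2\}$ and is supported in
$\{|\xi|\le3C,\ g\ge\delta/3\}$. Put
\[
\Theta(x)=\int_{\cS}\chi(hx)\,d\sigma(h).
\]
This function is $K$-invariant. By Lemma \ref{generic} and \eqref{sig}, we have
$\Theta\ll_\delta1$, and the functions $\xi\mapsto\Theta(h^{-1}\xi)$, for $h\in\cS$,
are uniformly Lipschitz on the support of $\chi$. For a suitable constant $C'$,
\[
\Vol_X(E_T)\gg_\delta\int_{E_T}\Theta\,d\Vol_X\ge
\tau\{|t_1|\le\log T-C'\}\int_E\chi\,d\Vol_X .
\]
The last integral is positive for small $\delta$. Hence $\Vol_X(E_T)\asymp D_T$,
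which is the order of growth stated in Theorem \ref{frames}.

\subsection{Completion of the proof.}
Call $x\in E$ \emph{regular} if $hx\in\Omega$ and $g(hx)>\delta$ for some $h\in\cS$.
By \eqref{sig} there is $c_\delta>0$ such that $\Theta\ge c_\delta$ at regular
points. So the weight $\varpi=\Theta/\max(\Theta,c_\delta)$ takes values in $[0,1]$
and equals $1$ at regular points. Put
\[
\psi_t(\xi)=\frac{\chi(\xi)}{\max(\Theta(a_t^{-1}\xi),c_\delta)},\qquad
f_{t,T}(k,\xi)=1_E(\xi)\,\psi_t(\xi)\,1_{\{\|k^{-1}a_t^{-1}\xi\|\le T\}} .
\]
The functions $\psi_t$ are uniformly bounded and uniformly Lipschitz. The function
$f_{t,T}$ vanishes unless $|t_1|\le\log T+O_\delta(1)$. By construction,
\begin{multline}\label{unfold}
\sum_{x\in Z\cap E_T}\varpi(x)-\int_{E_T}\varpi\,d\Vol_X\\
=\int_{\mathcal T}\int_K\Big(\sum_{x\in Z}f_{t,T}(k,a_tkx)-\int_Xf_{t,T}(k,\xi)\,d\Vol_X(\xi)\Big)d\nu(k)\,d\tau(t).
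\end{multline}

The integral over $K$ is bounded, by tameness. We claim that it tends to $0$ as
$a_t\to\infty$, uniformly in $T$. It suffices to check this along sequences on which
the signs of the $t_i$ are constant, $\psi_t$ converges uniformly, and
$T^{-1}a_t^{-1}$ converges to a matrix $L$. Proposition \ref{limit} then applies,
provided that the set $\{\xi\in X:\|k^{-1}L\xi\|=1\}$ is null for each $k$. The matrix
$L$ is supported on the coordinates expanded by $a_t^{-1}$. So the one parameter
subgroup $b_u=a_{u\operatorname{sign}(t)}$ satisfies $Lb_u=e^{-u}L$. The set in
question therefore meets each orbit of this measure preserving flow at most once,
and so it is null. This proves the claim.

Next consider the set of $t$, with $|t_1|\le\log T+O_\delta(1)$, for which some
simple component of $a_t$ lies in a fixed compact set. It has $\tau$-measure
$o(D_T)$. Indeed, it is bounded unless $p=q=r=2$. In that case it is contained in
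$\{|t_1|-|t_2|\ll1\}$ and has measure $O(T^2)$, whereas $D_T\asymp T^2\log T$. We
conclude that \eqref{unfold} is $o(D_T)$.

It remains to treat the points which are not regular. For them, \eqref{cover} holds
with $\Omega\cap\{g\le\delta\}$ in place of $\Omega$. Majorise the indicator function
of this set by $1_E\phi$, where $\phi:V^m\to[0,1]$ is continuous and supported in
$\{|\xi|\le2C,\ g\le2\delta\}$. By Proposition \ref{limit}, both the number of
non-regular points of $Z\cap E_T$ and the volume of the non-regular part of $E_T$ are
\[
\ll D_T\big(\Vol_X\{\xi\in E:|\xi|\le2C,\ g(\xi)\le2\delta\}+o(1)\big),
\]
with an implied constant independent of $\delta$. By Lemma \ref{generic}, the volume
on the right tends to $0$ with $\delta$. Hence $|Z\cap E_T|-\Vol_X(E_T)=o(D_T)$. Since
$\Vol_X(E_T)\asymp D_T$, both Theorems follow.\qed

\section{Counterexamples.}\label{counter}

We first show that the exponent in Theorem \ref{main}(I) cannot be increased, so that
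the critical cone must be removed in part (II).

\begin{prop}\label{sharp}
Suppose that $Y$ is critical for $V$ and that $HV_Y$ contains a nonzero integer vector
$v$. Then $\sup_{h\in H}\nu\{k:|hkv|\le\eps\}\gg\eps^{\theta(V)}$.
\end{prop}

\begin{proof}
The space $V_Y$ is invariant under $\exp(\fa)\bar N$, so $k_0v\in V_Y$ for some
$k_0\in K$. Let $a=\exp(tY)$. For $k\in(K\cap a^{-1}\cK a)k_0$ we have
$|akv|\ll e^{-t\omega_V(Y)}$. By \eqref{stab}, which holds for any $H$, these $k$ have
measure $\asymp e^{-2t\rho(Y)}=e^{-t\theta(V)\omega_V(Y)}$.
\end{proof}

Such a vector exists, for instance, whenever $H$ is defined and split over $\Q$.

\begin{prop}
Let $p>q\ge1$ and $m=p-1$. There is an irrational form of signature $(p,q)$ with
algebraic coefficients, and a set $R$, for which the formula of Theorem \ref{frames}
fails although all hypotheses other than \eqref{exc} hold.
\end{prop}

\begin{proof}
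Let $e_{\pm1},\dots,e_{\pm q},f_1,\dots,f_{p-q}$ be a basis of $\Z^d$, with
coordinates $u_{\pm i}$ and $y_i$, and let
\[
Q=2\sum u_iu_{-i}+\sqrt2\sum y_i^2 .
\]
Take $z_1,\dots,z_m\in\Z e_1+\dots+\Z e_q$ such that the last $q-1$ of them form a
primitive tuple. Then
\[
x=(f_1+z_1,\dots,f_{p-q}+z_{p-q},z_{p-q+1},\dots,z_m)
\]
is primitive, and $Q[x]=S_0$, where $S_0=\sqrt2I_{p-q}\oplus0$. There are
$\gg T^{q(p-1)}\asymp D_T$ such tuples of norm at most $T$. Let $R$ be a small closed
ball about $S_0$. As $R$ shrinks, the constants in \eqref{cover} and \eqref{volup}
stay fixed, while $\Vol_X(\Omega)\to0$. So for small $R$ the number of primitive tuples
exceeds twice the predicted main term for all large $T$.
\end{proof}

Finally, some Diophantine condition is needed in the critical case already for $m=1$.
This is shown by the examples in \cite[Theorem 2.2]{EMM1} and \cite[Section 6]{Sa}.

\end{document}
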